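\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Term}{\mathrm{Term}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[A.C. Laws and Global Large Solutions for Quasilinear NLS]{Almost Conservation Laws\\ and Global Large Solutions\\ to Quasilinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an almost conservation law for quasilinear Hamiltonian Schr\"odinger equations on the line and on the circle, and deduce global regularity for smooth data of any size. The result covers the superfluid film equation. It also shows that smooth solutions of the one-dimensional Euler--Korteweg system, with arbitrary capillarity, persist as long as the density stays away from zero and infinity.
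\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

We consider the initial value problem
\begin{align}
i\partial_t u&=E'(u),\qquad x\in\X,\ t\in\R,\label{eq}\\
u(x,0)&=u_0(x),\label{data}
\end{align}
where $\X$ is $\R$ or $\T=\R/2\pi\mathbb Z$, the unknown $u$ is complex valued, and $E'$ is the gradient, for the real $L^2$ inner product, of the energy
\begin{equation}\label{energy}
E(u)=\int_\X \tfrac12\, g_u(u_x,u_x)+W(u)\,dx .
\end{equation}
Here $g$ is a Riemannian metric on $\C=\R^2$ and $W$ is a real function. High frequencies obey the dispersion relation $\pm\sqrt{\det g_u}\,\xi^2$, so the equation is quasilinear unless $\det g$ is constant. Our aim is to show that smooth solutions, however large, do not form singularities.

Two instances of \eqref{eq} have been studied extensively. The first is
\begin{equation}\label{qnls}
iu_t+u_{xx}+\big(h(|u|^2)\big)_{xx}\,h'(|u|^2)\,u=f(|u|^2)u,
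\end{equation}
which for $h(r)=r$ is the superfluid film equation \cite{Kur}. The second is the Euler--Korteweg system for a capillary fluid of density $\rho>0$ and velocity $v$,
\begin{equation}\label{ek}
\rho_t+(\rho v)_x=0,\qquad
v_t+vv_x+G'(\rho)_x=\big(K(\rho)\rho_{xx}+\tfrac12K'(\rho)\rho_x^2\big)_x ,
\end{equation}
where $K>0$ is the capillarity and $G$ determines the pressure.

The local theory for regular data is well developed. See \cite{Pop,KPV,CJS,MMT} for quasilinear Schr\"odinger equations on Euclidean space, \cite{FI2} for tori, and \cite{BDD,BMM} for \eqref{ek}. These results need more regularity than the energy controls, so conservation of \eqref{energy} does not make the solutions global.

Global results for large data have relied on a reduction to a semilinear equation. This is possible for Schr\"odinger maps \cite{CSU,RRS,WZ}, which correspond to constant $\det g$. It is also possible for \eqref{ek} when $K=c/\rho$, or when $K=c\rho^{-5}$ (see \cite{BS}). In the quasilinear case the global results known to us concern small data. Ifrim and Tataru \cite{IT3} obtain global solutions on $\R$ for defocusing cubic equations, and long but finite lifespans without the defocusing assumption. Audiard and Haspot \cite{AH} treat the Euler--Korteweg system in dimensions three and higher. On tori, normal form methods give long but finite lifespans \cite{FI1,FGI}. As far as we know, global regularity for \eqref{qnls}, and for \eqref{ek} with general $K$, has been open for large data on the line, and even for small data on the circle.

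In form, our argument resembles the almost conservation approach of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. To follow a solution in $H^s$ they apply a multiplier $I_N$, equal to $1$ for $|\xi|\le N$ and to $(N/|\xi|)^{1-s}$ for large $\xi$. They show by bilinear estimates that the energy of $I_Nu$ changes little in one time step, and then iterate. Our modified energy corresponds to $s=3$. Using the method above the energy level in this way goes back to \cite{CKSTT3,Soh}.

There are two differences for a quasilinear equation. First, a fixed Fourier multiplier loses derivatives. We build $I_N$ from a first order operator $\D$ which depends on the solution and commutes with the flow up to terms quadratic in $u_x$. Second, the bilinear Strichartz estimates of the free equation are unavailable. We replace them by an interaction identity which is exact for $\D$.

Several ingredients come from earlier work. The interaction identity for constant coefficients is due to Planchon and Vega \cite{PV} and to Colliander, Grillakis and Tzirakis \cite{CGT}. Identities of this type were applied to quasilinear flows in \cite{IT3}, to periodic Schr\"odinger maps in \cite{WZ}, and together with the $I$-method in \cite{SZ}. Our splitting of a quartic symbol into a time derivative and products of null forms is modelled on the correction terms of \cite{CKSTT2} and on the division lemma of Ifrim and Tataru \cite{IT1}. Time steps of length $1/N$ on compact domains appear in \cite{BGT,Hani}, and energy estimates weighted by powers of the dispersion coefficient in \cite{BDD}.

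Write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives, and $H^\infty=\bigcap_nH^n$. We first assume that
\begin{equation}\label{hyp}
g,\ dW\in C_b^\infty(\R^2),\qquad g\ge c\,\mathrm{Id}\quad\text{for some }c>0 .
\end{equation}
Call a function $u_0:\R\to\C$ \emph{admissible} if $\partial_xu_0\in H^\infty(\X)$ and, in addition,
\begin{itemize}
\item for $\X=\R$, we have $dW(u_0)\in L^2$;
\item for $\X=\T$, both $g$ and $W$ are invariant under translation by the number $\ell=u_0(2\pi)-u_0(0)$.
\end{itemize}
In particular all smooth periodic functions are admissible on $\T$. A \emph{solution} is a function satisfying \eqref{eq}--\eqref{data} with $u-u_0\in C^1_tH^\infty_x$. Our main result is as follows.

\begin{theorem}\label{main}
Assume \eqref{hyp}, and let $\X=\R$ or $\T$. Then \eqref{eq}--\eqref{data} is globally well-posed for all admissible data.
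\end{theorem}

This means that there is a unique solution for all $t\in\R$, and that perturbations of the data which tend to zero in $H^\infty$ produce perturbations of the solution which tend to zero in $H^\infty$, locally uniformly in time. The proof gives the bound \eqref{growth} below, which is exponential in time whenever the energy controls $\|u_x\|_{L^2}$.

Hypothesis \eqref{hyp} matters only on the range of the solution. This leads to the following two theorems.

\begin{theorem}\label{thmnls}
Let $h,f$ be smooth real functions on $[0,\infty)$, let $F(r)=\int_0^rf$, and let $u_0\in H^\infty(\X)$. The solution of \eqref{qnls} exists in $H^\infty$ as long as $\|u(t)\|_{L^\infty}$ stays bounded. It is global if $F(r)\ge-C(r+r^q)$ for some $1\le q<3$. When $h(r)=r$, it is enough that $q<4$.
\end{theorem}

For $h(r)=r$ and $f(r)=-r^{q-1}$ with $q>4$, there are solutions on $\R$ which blow up \cite{CJS}.

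For \eqref{ek}, let $\rho_*>0$ be the density at infinity if $\X=\R$, and the mean density if $\X=\T$. Subtracting an affine function from $G$ does not change the system, so we assume $G(\rho_*)=G'(\rho_*)=0$. Then $G\ge0$ if the pressure is nondecreasing.

\begin{theorem}\label{thmek}
Let $K>0$ and $G$ be smooth on $(0,\infty)$, and let $\rho_0-\rho_*,\,v_0\in H^\infty(\X)$ with $\rho_0>0$. The smooth solution of \eqref{ek} exists as long as $\rho$ stays in a compact subset of $(0,\infty)$. It is global if $G\ge0$ and
\begin{equation}\label{threshold}
\int_\X\tfrac12\rho_0v_0^2+\tfrac12K(\rho_0)(\partial_x\rho_0)^2+G(\rho_0)\,dx
<2\min\Big(\int_0^{\rho_*}\!\sqrt{2KG},\ \int_{\rho_*}^\infty\!\sqrt{2KG}\Big).
\end{equation}
\end{theorem}

For example, take the pressure $\rho^\gamma$ with $\gamma>1$. Then data of small energy are global for every $K$. If $K=\rho^\alpha$ with $-2-\gamma\le\alpha\le-2$, the right side of \eqref{threshold} is infinite, and all data are global.

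Section \ref{sec2} sets up notation and constructs $\D$. Section \ref{sec3} contains the almost conservation law and the proof of Theorem \ref{main}. Section \ref{sec4} deduces Theorems \ref{thmnls} and \ref{thmek}. So that the paper is self-contained, Section \ref{sec5} supplies the local theory.

\section{Identities, Estimates, and Notation}\label{sec2}

We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_p$ for the norm of $L^p_x$. Let $\nabla$ be the Levi-Civita connection of $g$, and let $J_0$ be the matrix of multiplication by $i$. Put
\[
a=\sqrt{\det g},\qquad b=\sqrt a,\qquad J=a^{-1}J_0\,g,\qquad Y=-J_0\,dW .
\]
Then $J$ is rotation by a right angle for the metric $g$, and is parallel. Since $E'(u)=-g\nabla_xu_x+dW$, equation \eqref{eq} is the case $\mu=1$ of
\begin{equation}\label{geo}
u_t=a(u)J\nabla_xu_x+\mu Y(u).
\end{equation}
To allow for rescaling we take $0<\mu\le1$, and work on $\R/\lambda\mathbb Z$ with $\lambda\ge2\pi$ or on $\R$, where we set $\lambda=\infty$. All constants are independent of $\mu$ and $\lambda$. Reversing time replaces $(J,Y)$ by $(-J,-Y)$ and affects nothing below, so we consider only $t\ge0$.

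We use the orthonormal frame $e_1=\partial_1/|\partial_1|_g$, $e_2=Je_1$ to identify vector fields along $u$ with complex functions. Then $J$ becomes multiplication by $i$. Let $z$ and $w$ represent $u_x$ and $u_t$. We have $\nabla_x=\partial_x+iA_x$ and $\nabla_t=\partial_t+iA_t$, where $A_x$ and $A_t$ are the values of the real connection form on $u_x$ and $u_t$. Moreover
\begin{equation}\label{frame}
w=ia\nabla_xz+\mu Y,\qquad \nabla_tz=\nabla_xw,\qquad [\nabla_t,\nabla_x]=i\kappa(u)\im(\bar wz),
\end{equation}
where $\kappa$ is, up to sign, the curvature of $g$. Consequently
\begin{equation}\label{zeq}
\LL z=\mu\nabla_xY,\qquad\text{where}\quad \LL=\nabla_t-iH,\quad H=\nabla_x\,a\,\nabla_x .
\end{equation}

A \emph{coefficient} is a function $c(u)$ with $c\in C_b^\infty(\R^2;\C)$; in the periodic case we also require $c$ to be invariant under translation by $\ell$. Every coefficient that occurs below is determined by $g$ and $W$. A \emph{monomial} is an expression
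\[
c(u)\prod_{j=1}^d\partial_x^{k_j}z^{\iota_j},\qquad \iota_j=\pm,\quad z^+=z,\quad z^-=\bar z .
\]
Its \emph{degree} is $d$, its \emph{order} is $\sum k_j$, and its \emph{weight} is the sum of these two numbers. Let $\PP^d_m$ denote the finite sums of monomials of weight $m$ and degree at least $d$. In formulas, $\PP^d_m$ stands for some element of this class. Since $\partial_xc(u)$ is linear in $z,\bar z$ and $\partial_tc(u)$ is linear in $w,\bar w$, we get from \eqref{frame} that
\begin{equation}\label{calculus}
\partial_x\PP^d_m\subset\PP^d_{m+1},\qquad
\partial_t\PP^d_m\subset\PP^d_{m+2}+\mu\PP^d_m .
\end{equation}

We now define
\begin{equation}\label{defD}
\D=b\nabla_x+\tfrac12b_x+i\theta,\qquad \theta=-\tfrac12\,db(Ju_x),\qquad z_k=\D^kz .
\end{equation}
The operator $\D$ is skew-adjoint on $L^2$. By induction $z_k=b^k\partial_x^kz+\PP^2_{k+1}$. Hence the classes $\PP^d_m$ do not change if we write monomials in terms of the $z_k$ instead of the $\partial_x^kz$, and we do so freely. We also introduce the null forms
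\[
B_+(\phi,\psi)=(\D\phi)\bar\psi+\phi\,\overline{\D\psi},\qquad
B_-(\phi,\psi)=(\D\phi)\psi-\phi\,\D\psi .
\]
Direct computation gives
\begin{align}
B_+(\phi,\psi)&=\partial_x(b\,\phi\bar\psi),\label{Bder}\\
|B_-(\phi,\psi)|^2&=|B_+(\phi,\psi)|^2-B_+(\phi,\phi)B_+(\psi,\psi).\label{Bpm}
\end{align}
In particular \eqref{Bder} implies
\begin{equation}\label{sob}
\|\phi\|_\infty^2\lesssim\|\phi\|_2^2+\|\D\phi\|_2^2 .
\end{equation}

The following lemma is the reason for the choice \eqref{defD}. The commutator has no terms linear in $z$, apart from those carrying the factor $\mu$. Among the quadratic terms, the only one containing both $z$ and $\bar z$ is a null form.

\begin{lemma}\label{comm}
If $u$ solves \eqref{geo}, then there are coefficients $c_0,\dots,c_4$ such that
\begin{equation}\label{commform}
[\LL,\D]=\big(\re(c_1z^2)+\mu c_4\big)\D+c_0B_+(z,z)+c_2zz_1+c_3\overline{zz_1}+\PP^3_3+\mu\PP^1_1 .
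\end{equation}
\end{lemma}

\begin{proof}
Let $\D_0=b\nabla_x+\frac12b_x$. Then $H=\D_0^2-V$ with $V=\frac12bb_{xx}+\frac14b_x^2$. Thus
\begin{gather*}
[H,\D_0]=bV_x,\qquad [H,\theta]=2a\theta_x\nabla_x+(a\theta_x)_x,\\
[\nabla_t,\D_0]=b_t\nabla_x+\tfrac12b_{xt}+ib\kappa\im(\bar wz).
\end{gather*}
It follows that $[\LL,\D]=\eta\nabla_x+\frac12\eta_x+i\zeta$, where
\[
\eta=b_t+2a\theta_x,\qquad \zeta=\theta_t-bV_x+b\kappa\im(\bar wz).
\]
Let $S$ be the covariant Hessian of $b$. We regard $db$ and $S$ as real forms on $\C$ by means of the frame, and write $z'=\nabla_xz$, $z''=\nabla_x^2z$. Then
\[
b_t=a\,db(iz')+\mu\,db(Y),\qquad \theta_x=-\tfrac12db(iz')-\tfrac12S(z,iz),
\]
so that
\begin{equation}\label{eta}
\eta=-aS(z,iz)+\mu\,db(Y).
\end{equation}
Next, \eqref{frame} and \eqref{zeq} give
\begin{align*}
\theta_t&=-\tfrac12db(i\nabla_tz)-\tfrac12S(w,iz)\\
&=\tfrac a2\,db(z'')+bb_x\,db(z')-\tfrac a2S(iz,iz')+\mu\PP^1_1 .
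\end{align*}
On the other hand, $b_{xx}=db(z')+S(z,z)$ and $b_{xxx}=db(z'')+3S(z,z')+\PP^3_3$. Therefore
\[
bV_x=\tfrac a2b_{xxx}+bb_xb_{xx}
=\tfrac a2\,db(z'')+bb_x\,db(z')+\tfrac{3a}2S(z,z')+\PP^3_3 .
\]
Finally $\im(\bar wz)=-a\re(\bar zz')+\mu\PP^1_1$. The terms containing $db(z'')$ and $db(z')$ cancel, leaving
\begin{equation}\label{zeta}
\zeta=-\tfrac a2S(iz,iz')-\tfrac{3a}2S(z,z')-ab\kappa\re(\bar zz')+\PP^3_3+\mu\PP^1_1 .
\end{equation}

Every symmetric real bilinear form on $\C$ can be written as $c\re(\bar\phi\psi)+\re(c'\phi\psi)$ with $c$ real. Applied to $S$, this shows that the first term of \eqref{eta} has the form $\re(cz^2)$. The first three terms of \eqref{zeta} are symmetric in $z$ and $z'$, so their sum has the form $c\re(\bar zz')+\re(c'zz')$. Now substitute $b\nabla_x=\D+\PP^1_1$, and note that $2\re(\bar zz_1)=B_+(z,z)$. This gives \eqref{commform}.
\end{proof}

From \eqref{zeq}, Lemma \ref{comm} and induction on $k$ we obtain
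\begin{equation}\label{Lzk}
\LL z\in\mu\PP^1_1,\qquad \LL z_k\in\PP^3_{k+3}+\mu\PP^1_{k+1}.
\end{equation}
All monomials in $\LL z_k$ therefore have order at most $k$. We will also use the cruder formulas
\begin{equation}\label{crude}
b\,\partial_xz_k=z_{k+1}+\PP^2_{k+2},\qquad
\partial_tz_k=iz_{k+2}+\PP^2_{k+3}+\mu\PP^1_{k+1}.
\end{equation}

The operator $\LL$ has a local conservation law. For any $\phi$ and $\psi$,
\[
\partial_t(\bar\phi\psi)=\partial_x\big[ia(\bar\phi\nabla_x\psi-\overline{\nabla_x\phi}\,\psi)\big]+\overline{\LL\phi}\,\psi+\bar\phi\,\LL\psi .
\]
In terms of $\D$ this reads
\begin{equation}\label{law}
\partial_t(\bar\phi\psi)=\partial_x\big[ib(\bar\phi\,\D\psi-\overline{\D\phi}\,\psi)+2b\theta\,\bar\phi\psi\big]+\overline{\LL\phi}\,\psi+\bar\phi\,\LL\psi .
\end{equation}
In particular,
\begin{equation}\label{L2}
\frac d{dt}\|z_k\|_2^2=2\re\int\bar z_k\,\LL z_k\,dx .
\end{equation}

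We close the section with the local theory, which is proved in Section \ref{sec5}.

\begin{proposition}\label{local}
Assume \eqref{hyp}. Each admissible $u_0$ has a unique maximal solution. If its forward lifespan $T_+$ is finite, then $\|z\|_\infty$ is unbounded on $[0,T_+)$. On a bounded time interval, $\|z\|_{H^n}$ is controlled by its initial value and $\sup\|z\|_\infty$. Two solutions with $u_0-\tilde u_0\in H^\infty$ satisfy
\begin{equation}\label{lip}
\|u(t)-\tilde u(t)\|_2\le Ce^{Ct}\|u_0-\tilde u_0\|_2 ,
\end{equation}
where $C$ depends on bounds for $u_x$ and $\tilde u_x$ in $H^2$.
\end{proposition}

\section{Almost Conservation and Proof of Theorem \ref{main}}\label{sec3}

For $N\ge1$ define
\[
I_N=1+iN^{-2}\D^2 .
\]
This operator is close to the identity on frequencies much smaller than $N$, and has size $(|\xi|/N)^2$ on larger ones. Since $\D^2$ is symmetric, the modified energy is
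\begin{equation}\label{EN}
E_N(t):=\|I_Nz(t)\|_2^2=\|z(t)\|_2^2+N^{-4}\|z_2(t)\|_2^2 .
\end{equation}
It controls the solution: skew-adjointness and \eqref{sob} give
\begin{equation}\label{control}
\|z_1\|_2^2\le\|z\|_2\|z_2\|_2,\qquad \|z\|_\infty+\|z_1\|_\infty\lesssim\|z\|_2+\|z_2\|_2 .
\end{equation}
The main estimate of the paper is the following almost conservation law.

\begin{proposition}\label{ac}
For each $E_*\ge1$ there are constants $N_0,C_0$, depending only on $E_*$, $g$ and $W$, with the following property. Let $N\ge N_0$, and let $u$ solve \eqref{eq} on $[0,T_0]$, where $T_0\le N^{-1}$. If $E_N(0)\le E_*$, then
\begin{equation}\label{increment}
|E_N(t)-E_N(0)|\le C_0N^{-1}\qquad\text{for all }t\in[0,T_0].
\end{equation}
\end{proposition}

\noindent\textbf{Remark.} The iteration below has no room to spare. With $N^{-\alpha}$ on the right of \eqref{increment}, it would reach only times of order $N^{\alpha-1}$. For $\alpha<1$ this would not rule out blow-up.

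\medskip
We begin by deducing Theorem \ref{main}. By \eqref{Lzk} and \eqref{L2}, $\|z(t)\|_2\le e^{Ct}\|z(0)\|_2$. So on any bounded interval of existence we have $\|z(t)\|_2\le M$ for some $M\ge1$. Take $N_0$ and $C_0$ from Proposition \ref{ac} with $E_*=4M^2$; we may assume $N_0\ge C_0$. Put
\[
\Theta(t)=\max\big(\|z_2(t)\|_2,\ MN_0^2\big).
\]
Given $t_0$, choose $N\ge N_0$ so that $\Theta(t_0)=MN^2$. Then $E_N(t_0)\le2M^2$. We may apply Proposition \ref{ac} at least $M^2N/C_0$ times in succession before $E_N$ can exceed $4M^2$. Each step has length $1/N$. Hence $E_N(t)\le4M^2$ for $t_0\le t\le t_0+\delta$, where $\delta=M^2/C_0$ does not depend on $N$. By \eqref{EN}, $\Theta$ at most doubles in time $\delta$. Therefore
\begin{equation}\label{growth}
\|z_2(t)\|_2\le2^{1+t/\delta}\max\big(\|z_2(0)\|_2,\ MN_0^2\big).
\end{equation}
By \eqref{control}, $\|z\|_\infty$ stays bounded on bounded time intervals. Proposition \ref{local} then gives global existence and bounds in every $H^n$. Continuous dependence follows by interpolating these bounds with \eqref{lip}.

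We turn to Proposition \ref{ac}. By a continuity argument, it is enough to prove \eqref{increment} under the assumption that $E_N\le2E_*$ on $[0,T_0]$. From now on implicit constants may depend on $E_*$.

Replace $u$ by $u(x/N,t/N^2)$, and set $\eps=N^{-1/2}$. The new function solves \eqref{geo} on an interval $[0,T]$. The function $z_k$ acquires a factor $N^{-k-1}$, so the new value of $\|z\|_2^2+\|z_2\|_2^2$ is $\eps^2E_N$. Thus
\begin{equation}\label{small}
\mu=\eps^4,\qquad\lambda\ge\eps^{-2},\qquad T\le\eps^{-2},\qquad
\sup_{[0,T]}\big(\|z\|_2+\|z_2\|_2\big)\lesssim\eps ,
\end{equation}
and our goal becomes
\begin{equation}\label{goal}
\Big[\|z\|_2^2+\|z_2\|_2^2\Big]_{t=0}^{t=T}=O(\eps^4).
\end{equation}
(The same argument applies with $T$ replaced by any earlier time.)

Let $U(t)=\|z(t)\|_\infty+\|z_1(t)\|_\infty$. By \eqref{control}, $\|z_1\|_2+U\lesssim\eps$. A monomial of order at most two contains at most one factor $z_2$ or $\bar z_2$. So \eqref{Lzk} gives
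\begin{equation}\label{source}
\|\LL z_k\|_2\lesssim\eps U^2+\mu\eps\lesssim\eps^3,\qquad k=0,1,2 .
\end{equation}
Used directly in \eqref{L2}, this would bound the left side of \eqref{goal} only by $\eps^2$. The missing factor $\eps^2$ comes from the next estimate.

\begin{proposition}\label{bilinear}
Assume \eqref{small}. Then for $j,l\in\{0,1\}$,
\begin{equation}\label{bil}
\int_0^T\!\!\int|B_\pm(z_j,z_l)|^2\,dx\,dt\lesssim\eps^4 .
\end{equation}
Moreover,
\begin{equation}\label{U3}
\int_0^TU(t)^3\,dt\lesssim\eps^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $j=0,1$ put
\[
m_j=|z_j|^2,\qquad F_j=\bar z_jz_{j+1},\qquad p_j=\im F_j .
\]
By \eqref{Bder},
\begin{equation}\label{ders}
\partial_x(bm_j)=2\re F_j,\qquad \partial_x(bF_j)=\bar z_jz_{j+2}+|z_{j+1}|^2 .
\end{equation}
Apply \eqref{law} to the pairs $(z_j,z_j)$ and $(z_j,z_{j+1})$, and use \eqref{ders}. This gives
\[
\partial_tm_j+\partial_x\tau_j=r_j,\qquad \partial_tp_j+\partial_x\sigma_j=s_j,
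\]
with the fluxes
\[
\tau_j=2bp_j-2b\theta m_j,\qquad
\sigma_j=2b|z_{j+1}|^2-b\,\partial_x(b\re F_j)-2b\theta p_j .
\]
By \eqref{source}, $\|r_j\|_1+\|s_j\|_1\lesssim\eps^4$. We also have $\|m_j\|_1+\|p_j\|_1+\|\tau_j\|_1\lesssim\eps^2$. One integration by parts shows that $|\int\sigma_j\,dx|\lesssim\eps^2$.

Let $k(x)=\frac12\operatorname{sgn}x$ on the line. On the circle let $k$ be the periodic function equal to $\frac12-x/\lambda$ on $(0,\lambda)$. In both cases $|k|\le\frac12$ and $k'=\delta_0-\lambda^{-1}$. Define
\[
M_{jl}(t)=\iint k(x-y)\,p_j(x,t)\,m_l(y,t)\,dx\,dy=O(\eps^4).
\]
Differentiating and integrating by parts, we find
\begin{align*}
M_{jl}'&=\int(\sigma_jm_l-p_j\tau_l)\,dx-\frac1\lambda\Big(\int\sigma_j\int m_l-\int p_j\int\tau_l\Big)\\
&\qquad+\iint k(x-y)\big(s_j(x)m_l(y)+p_j(x)r_l(y)\big)\,dx\,dy .
\end{align*}
The last two terms are $O(\eps^6)$, since $\lambda^{-1}\le\eps^2$. In the first term the contributions of $\theta$ cancel. By \eqref{ders},
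\[
-\int bm_l\,\partial_x(b\re F_j)\,dx=2\int b\re F_j\re F_l\,dx .
\]
Hence
\[
M_{jl}'=2\int b\big(|z_{j+1}|^2|z_l|^2+\re(F_jF_l)\big)\,dx+O(\eps^6).
\]
Adding the same identity with $j$ and $l$ exchanged completes a square:
\[
(M_{jl}+M_{lj})'=2\int b\,|B_+(z_j,z_l)|^2\,dx+O(\eps^6).
\]
Integration over $[0,T]$ proves \eqref{bil} for $B_+$. The bound for $B_-$ follows from \eqref{Bpm}.

For \eqref{U3}, let $\varrho=bm_j\ge0$, so that $\varrho_x=B_+(z_j,z_j)$. Integrating $\partial_x\varrho^{3/2}$ gives
\[
\|\varrho\|_\infty^{3/2}\lesssim(\lambda^{-1}\|\varrho\|_1)^{3/2}+\|\varrho\|_1^{1/2}\|\varrho_x\|_2 .
\]
By \eqref{bil} and Cauchy--Schwarz, the time integral of the right side is at most a constant times $T\eps^6+\eps\,T^{1/2}\eps^2\lesssim\eps^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ac}]
By \eqref{Lzk} and \eqref{L2}, the increment of $\|z\|_2^2$ is $O(T\mu\eps^2)=O(\eps^4)$. For the increment of $\|z_2\|_2^2$ we write
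\[
\LL z_2=[\LL,\D]z_1+\D[\LL,\D]z+\D^2\LL z
\]
and apply Lemma \ref{comm}. This shows that
\[
\Big[\|z_2\|_2^2\Big]_0^T=2\re\,(\Term_1+\Term_2),
\]
where $\Term_1$ is the space-time integral of an element of $\PP^5_8+\mu\PP^2_6$, and $\Term_2$ is the space-time integral of the monomials of degree four and order four.

We first consider $\Term_1$. We claim that
\begin{equation}\label{errors}
\int_0^T\!\!\int R\,dx\,dt=O(\eps^4)\qquad\text{for every }R\in\PP^5_8+\mu\PP^2_6 .
\end{equation}
Each monomial in $R$ has degree $d\ge2$ and order at most four. If it contains a factor $z_k^\pm$ with $k\ge3$, we use the first formula in \eqref{crude} and integrate by parts. Each resulting monomial has either smaller order, or the same order and a smaller largest index. None has smaller degree. Repeating this, we are left with monomials in $z,z_1,z_2$ and their conjugates, containing at most two factors $z_2^\pm$. Place the two factors of highest index in $L^2$ and the others in $L^\infty$. The spatial integral is then $O(\eps^2U^{d-2})$. So the left side of \eqref{errors} is
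\[
O\Big(\eps^2\int_0^TU^3\,dt+T\mu\eps^2\Big),
\]
which is $O(\eps^4)$ by \eqref{U3}. This proves \eqref{errors} and disposes of $\Term_1$.

For $\Term_2$ we use symbols. Fix signs $\iota_1,\dots,\iota_4$ and a coefficient $c$. Define a linear functional on polynomials in $X_1,\dots,X_4$ by
\[
\Lambda\big(X_1^{k_1}X_2^{k_2}X_3^{k_3}X_4^{k_4}\big)=\int_0^T\!\!\int c(u)\prod_{j=1}^4z_{k_j}^{\iota_j}\,dx\,dt .
\]
Put $\xi_j=\iota_jX_j$. Let $\mathcal I$ be the ideal generated by
\begin{equation}\label{gens}
\sum_j\iota_j\xi_j,\qquad\sum_j\iota_j\xi_j^2,\qquad
(\xi_j-\xi_k)(\xi_l-\xi_m)\quad\text{for }\{j,k,l,m\}=\{1,2,3,4\}.
\end{equation}

\begin{lemma}\label{ideal}
If $P\in\mathcal I$ is homogeneous of degree four, then $\Lambda(P)=O(\eps^4)$.
\end{lemma}

\begin{proof}
First let $P=(\sum_jX_j)\prod_jX_j^{k_j}$ with $\sum k_j=3$. By \eqref{crude}, the integrand of $\Lambda(P)$ equals
\[
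\partial_x\Big(bc\prod_jz_{k_j}^{\iota_j}\Big)+\PP^5_8 .
\]
So \eqref{errors} applies. This handles all multiples of the first generator.

The other generators are multiplied by quadratic polynomials. Modulo $\sum_jX_j$ we have $X_j^2=-\sum_{k\ne j}X_jX_k$. It is therefore enough to consider multipliers $Q=\prod_jX_j^{k_j}$ with $\sum k_j=2$ and every $k_j\in\{0,1\}$.

Let $P=Q\sum_j\iota_j\xi_j^2$. By \eqref{calculus} and \eqref{crude}, the integrand of $\Lambda(P)$ equals
\[
-i\,\partial_t\Big(c\prod_jz_{k_j}^{\iota_j}\Big)+\PP^5_8+\mu\PP^4_6 .
\]
The boundary terms at $t=0$ and $t=T$ are $O(\eps^2U^2)=O(\eps^4)$. The rest is covered by \eqref{errors}.

Finally let $P=Q\,(\xi_j-\xi_k)(\xi_l-\xi_m)$. Up to sign and conjugation, the factor $\xi_j-\xi_k$ produces the form $B_+$ if $\iota_j\neq\iota_k$, and the form $B_-$ if $\iota_j=\iota_k$. So the integrand is $c$ times a product of two null forms, with all arguments in $\{z,z_1\}$. Cauchy--Schwarz and \eqref{bil} give $\Lambda(P)=O(\eps^4)$.
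\end{proof}

We write $\equiv$ for congruence modulo $\mathcal I$. The terms of \eqref{commform} give rise to two cases.

\medskip
\noindent\textbf{$\Term_2$, Case 1: the contributions of $c_1,c_2,c_3$.}
These terms of \eqref{commform} contain two unconjugated factors or two conjugated ones. They act on an unconjugated factor, and the result is multiplied by $\bar z_2$. After relabelling, and conjugating if necessary, the signs are $(+,+,+,-)$.

We show that every homogeneous quartic polynomial lies in $\mathcal I$. The first generator gives $\xi_4\equiv\xi_1+\xi_2+\xi_3$. The second then gives
\[
e:=\xi_1\xi_2+\xi_1\xi_3+\xi_2\xi_3\equiv0 .
\]
Since $(\xi_1-\xi_2)(\xi_3-\xi_4)\equiv\xi_2^2-\xi_1^2$, and similarly for the other pairings, we have $\xi_1^2\equiv\xi_2^2\equiv\xi_3^2$. Write $s=\xi_1^2$. Every quartic monomial in $\xi_1,\xi_2,\xi_3$ is then congruent to $s^2$ or to $s\xi_j\xi_k$ with $1\le j<k\le3$. Now
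\[
0\equiv\xi_1\xi_2\,e\equiv s^2+s(\xi_1\xi_3+\xi_2\xi_3)\equiv s^2-s\xi_1\xi_2 .
\]
By symmetry $s\xi_j\xi_k\equiv s^2$ for each such pair. Hence $0\equiv se\equiv3s^2$, and all quartic monomials lie in $\mathcal I$. By Lemma \ref{ideal}, this case contributes $O(\eps^4)$.

\medskip
\noindent\textbf{$\Term_2$, Case 2: the contribution of $c_0$.}
This is the quartic part of the integral of
\[
\bar z_2\,\big(c_0B_+(z,z)z_1+\D(c_0B_+(z,z)z)\big).
\]
The signs are $(+,+,-,-)$. If the two entries of $B_+$ carry the labels $1$ and $3$, the symbol is
\[
P=(X_1+X_3)(X_1+2X_2+X_3)X_4^2 .
\]
Set
\[
\alpha=\xi_1-\xi_3=X_1+X_3,\qquad\beta=\xi_1-\xi_4,\qquad\gamma=\xi_1+\xi_2 .
\]
These are coordinates on the hyperplane $\xi_1+\xi_2=\xi_3+\xi_4$. On that hyperplane,
\[
(\xi_1-\xi_3)(\xi_2-\xi_4)=-\alpha^2,\qquad \xi_1^2+\xi_2^2-\xi_3^2-\xi_4^2=2\alpha\beta .
\]
Thus $\alpha^2\equiv\alpha\beta\equiv0$. Since $P$ is divisible by $\alpha$, it is congruent to a constant multiple of $\alpha\gamma^3$. The functional $\Lambda$ is unchanged if we exchange the labels $1,2$ and also the labels $3,4$. Therefore
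\[
2\Lambda(\alpha\gamma^3)=\Lambda\big((\xi_1-\xi_3+\xi_2-\xi_4)\gamma^3\big).
\]
The polynomial on the right lies in $\mathcal I$. By Lemma \ref{ideal}, this case also contributes $O(\eps^4)$.

\medskip
This proves \eqref{goal}, and with it Proposition \ref{ac}.
\end{proof}

\section{Proof of Theorems \ref{thmnls} and \ref{thmek}}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thmnls}]
Equation \eqref{qnls} is \eqref{eq} for the energy
\[
E(u)=\int\tfrac12|u_x|^2+\tfrac14\big|\partial_xh(|u|^2)\big|^2+\tfrac12F(|u|^2)\,dx .
\]
That is,
\[
g_u(\phi,\phi)=|\phi|^2+2h'(|u|^2)^2\big(\re\bar u\phi\big)^2,\qquad W(u)=\tfrac12F(|u|^2).
\]
Given $R>\|u_0\|_\infty$, choose a compactly supported smooth function $0\le\chi\le1$ which equals $1$ on $\{|u|\le R\}$. Replace $g$ by $\chi g+(1-\chi)\mathrm{Id}$ and $W$ by $\chi W$. Then \eqref{hyp} holds and $u_0$ is admissible. The global solution given by Theorem \ref{main} solves \eqref{qnls} as long as $\|u(t)\|_\infty<R$. By uniqueness, the solutions for different $R$ agree during that time. This proves the first assertion.

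Solutions of \eqref{qnls} conserve $E$ and $\|u\|_2$. If $F(r)\ge-C(r+r^q)$, it follows that
\[
\|u_x\|_2^2+\|\partial_xh(|u|^2)\|_2^2\lesssim1+\|u\|_\infty^{2(q-1)},
\]
with a constant depending on the data. The Gagliardo--Nirenberg inequalities give
\[
\|u\|_\infty^4\lesssim1+\|u_x\|_2^2,\qquad \|u\|_\infty^6\lesssim1+\|\partial_x|u|^2\|_2^2 .
\]
Hence $\|u\|_\infty$ is bounded if $q<3$, or if $q<4$ and $h(r)=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmek}]
Let $\Phi_0(x)=\int_0^xv_0$. Write $u=\rho+i\Phi$, and take
\[
g=K(\rho)\,d\rho^2+\rho\,d\Phi^2,\qquad W=G(\rho).
\]
Then \eqref{eq} reads
\[
\rho_t=-(\rho\Phi_x)_x,\qquad
\Phi_t=-\tfrac12\Phi_x^2-G'(\rho)+K\rho_{xx}+\tfrac12K'\rho_x^2 ,
\]
so $(\rho,\Phi_x)$ solves \eqref{ek}. Conversely, a smooth solution of \eqref{ek} determines $\Phi$ by integrating the second equation in time.

Modify $g$ and $W$ as in the previous proof, using a cutoff which depends only on $\rho$ and equals $1$ on a large compact interval in $(0,\infty)$. Then \eqref{hyp} holds. The data are admissible: on $\R$ because $G'(\rho_*)=0$, and on $\T$ because $g$ and $W$ do not depend on $\Phi$. Theorem \ref{main} gives the first assertion.

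Now suppose $G\ge0$, and let $\Psi(r)=\int_{\rho_*}^r\sqrt{2KG}$. On $\R$ the density tends to $\rho_*$ at both ends. On $\T$ it takes the value $\rho_*$ somewhere, since its mean is conserved. In either case, for every $x$,
\[
2|\Psi(\rho(x,t))|\le\int\sqrt{2KG}\,|\rho_x|\,dx\le\int\tfrac12K\rho_x^2+G\,dx\le E(u_0).
\]
By \eqref{threshold}, $\rho$ stays in a fixed compact subset of $(0,\infty)$, so the solution is global.
\end{proof}

\section{Proof of Proposition \ref{local}}\label{sec5}

Here $\mu=1$ and $\lambda\in\{2\pi,\infty\}$. We use the following consequence of the H\"older and Gagliardo--Nirenberg inequalities. If $r\ge1$, $d\ge2$, each $k_j\le r$, and $k=\sum k_j\le2r$, then
\begin{equation}\label{GN}
\int\prod_{j=1}^d|\partial_x^{k_j}z|\,dx\lesssim\|z\|_\infty^{d-2}\,\|z\|_2^{2-k/r}\,\|z\|_{H^r}^{k/r}.
\end{equation}
For $n\ge1$ let $\mathcal E_n=\|z\|_2^2+\|z_n\|_2^2$. Since $z_n-b^n\partial_x^nz$ has order at most $n-1$, \eqref{GN} shows that $\mathcal E_n$ is comparable to $\|z\|_{H^n}^2$, with constants depending on $\|z\|_\infty$.

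\medskip
\noindent\textbf{Existence.} For $0<\nu\le1$ consider the regularized equation
\begin{equation}\label{visc}
u_t=aJ\nabla_xu_x+Y(u)-\nu\nabla_x^3u_x .
\end{equation}
The function $y=u-u_0$ satisfies $y_t+\nu y_{xxxx}=\mathcal G(y)$. Because $u_0$ is admissible, $\mathcal G$ is Lipschitz on bounded sets from $H^n$ to $H^{n-3}$ for every $n\ge4$. Standard semilinear parabolic theory gives a solution in $H^\infty$, which continues as long as its Sobolev norms stay bounded.

The time derivative of $z_n$ depends linearly on $u_t$, so we may treat the terms of \eqref{visc} separately. By \eqref{Lzk}, \eqref{L2} and \eqref{GN}, the first two terms contribute at most $C_n(\|z\|_\infty)\mathcal E_n$ to $\mathcal E_n'$.

The last term contributes $-\nu b^n\partial_x^{n+4}z+\nu\PP^2_{n+5}$ to $\partial_tz_n$. Its contribution to $\frac d{dt}\|z_n\|_2^2$ is therefore
\[
-2\nu\|b^n\partial_x^{n+2}z\|_2^2+\nu\int\PP^3_{2n+6}\,dx .
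\]
The monomials in the last integral have order at most $2n+3$. After integrating by parts, no factor carries more than $n+2$ derivatives. By \eqref{GN} with $r=n+2$ and Young's inequality, the integral is absorbed by the negative term, up to an error $C_n(\|z\|_\infty)\|z\|_2^2$. The same computation applies to $\|z\|_2^2$. Thus
\begin{equation}\label{tame}
\mathcal E_n'\le C_n(\|z\|_\infty)\,\mathcal E_n\qquad\text{uniformly in }\nu .
\end{equation}
This also holds for smooth solutions with $\nu=0$.

By \eqref{sob}, $\|z\|_\infty^2\lesssim\mathcal E_1$. So \eqref{tame} bounds first $\mathcal E_1$, and then every $\mathcal E_n$, on a time interval which depends only on $\mathcal E_1(0)$. The norm $\|y\|_2$ is bounded by integrating \eqref{visc} in time, since $\|Y(u)\|_2\lesssim\|Y(u_0)\|_2+\|y\|_2$. The equation then bounds the time derivatives of $y$ in every $H^n$. Letting $\nu\to0$ and using the Arzel\`a--Ascoli theorem, we obtain a solution of \eqref{eq}. The higher order bounds and the continuation criterion follow from \eqref{tame}.

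\medskip
\noindent\textbf{Uniqueness.} Let $\omega=\tilde u-u$, regarded as a vector field along $u$. In coordinates, $\nabla_xu_x=u_{xx}+\Gamma_u(u_x,u_x)$, where $\Gamma$ denotes the Christoffel symbols. Subtracting the two equations gives
\begin{align*}
\omega_t&=aJ\big(\omega_{xx}+2\Gamma_u(u_x,\omega_x)\big)+O(|\omega|+|\omega_x|^2)\\
&=aJ\nabla_x^2\omega+O(|\omega|+|\omega_x|^2),
\end{align*}
where $a$ and $J$ are evaluated at $u$. Since $\int g_u(J\nabla_x^2\omega,\omega)\,dx=0$, we get
\[
\frac d{dt}\int a^{-1}g_u(\omega,\omega)\,dx\lesssim\|\omega\|_2^2+\|\omega\|_2\|\omega_x\|_4^2 .
\]
An integration by parts shows that $\|\omega_x\|_4^2\lesssim\|\omega\|_2\|\omega_{xx}\|_\infty$. Gronwall's inequality now gives \eqref{lip}, and in particular uniqueness. \qed

\end{document}
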